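\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\def\C{\mathbb C}
\def\Q{\mathbb Q}
\def\Z{\mathbb Z}
\def\L{\mathcal L}
\def\K{\mathcal K}
\def\B{\mathcal B}
\def\O{\mathcal O}
\def\g{\mathfrak g}
\def\p{\mathfrak p}
\def\m{\mathfrak m}
\def\ol{\overline}
\DeclareMathOperator{\Li}{Li}
\DeclareMathOperator{\Cor}{Cor}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator*{\Res}{Res}
\DeclareMathOperator{\dlog}{dlog}

\begin{document}

\title[Classical polylogarithms of large weight]{Goncharov's freeness conjecture and classical polylogarithms of large weight}
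\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A. Goncharov conjectured that a combination of multiple polylogarithms with vanishing truncated cobracket is a combination of classical polylogarithms. We prove this, up to a constant, on every smooth complex variety in all sufficiently large weights. The proof is based on the study of the poles of a generating function of single-valued periods. We also show that $\Li_a(x)\wedge\Li_b(y)$ is a truncated cobracket over the field $\C(x,y)$ itself, without extraction of roots.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

All Lie coalgebras in this paper, and their exterior powers, are taken over $\Q$.

For a field $F$, A. Goncharov \cite{Gon95} defined the polylogarithmic complexes
$$\Gamma(F,n)\colon\ \B_n(F)\to\B_{n-1}(F)\otimes F^\times\to\dots\to\Lambda^nF^\times$$
and conjectured that they compute rational motivic cohomology. One consequence would be the strong Suslin reciprocity law: for a curve $X$ over an algebraically closed field $k$, the total residue $\Gamma(k(X),n)\to\Gamma(k,n-1)[-1]$ is homotopic to zero. For $n=3$ this was proved by D. Rudenko \cite{Rud21}, and V. Bolbachan \cite{Bol21} made the homotopy functorial.

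In weight at most three every multiple polylogarithm reduces to classical ones. In higher weight this is false, and one has to explain why classical polylogarithms should still suffice. Let $\L(F)$ be the conjectural Lie coalgebra of mixed Tate motives over $F$. Its \emph{truncated cobracket} $\ol\delta$ is the cobracket with all terms containing a factor of weight one omitted. The explanation proposed in \cite{Gon94} (see also \cite[Section 3.3]{Dup}) is the freeness conjecture:

\begin{conjecture}\label{conj}
\begin{enumerate}
\item[(a)] For $n\geq2$ the kernel of $\ol\delta$ on $\L_n(F)$ is spanned by the classical polylogarithms $\Li_n(u)$.
\item[(b)] The Lie coalgebra $(\L_{\geq2}(F),\ol\delta)$ is cofree. In particular, all the elements $\Li_a(x)\wedge\Li_b(y)$ with $a,b\geq 2$ lie in the image of $\ol\delta$.
\end{enumerate}
\end{conjecture}

Part (a) is also the first case of the depth conjecture \cite[Conjecture 7.6]{Gon01}. For multiple polylogarithms it is known when $n\leq4$, the case $n=4$ being due to H. Gangl \cite{Gan} (see also \cite{GR}). We know of no proof for function fields in any weight $n\geq5$. The other known cases of the depth conjecture \cite{Rud23,MR,Cha} concern depth at least half of the weight. Towards part (b), S. Charlton, H. Gangl, D. Radchenko and D. Rudenko \cite{CGRR} proved the surjectivity part of the depth conjecture over quadratically closed fields; their formulas involve roots of the arguments. For the recent progress on the relation with $K$-theory we refer to \cite{Bol24,KRS1,KRS2}.

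In this paper we work with function fields of complex varieties and with the Hodge version of $\L$, which is defined unconditionally. We prove part (a) on any given variety in all sufficiently large weights. We also prove the last assertion of part (b) without adjoining roots.

\begin{remark}
\begin{enumerate}
\item We do not prove Conjecture \ref{conj} in full, nor the reciprocity law in higher weight. The bound on the weight in our main theorem depends on the variety, and our proof does not make it effective.
\item Over a point the Hodge coalgebra is much larger than the motivic one is expected to be. For this reason part (a) is proved modulo constants.
\end{enumerate}
\end{remark}

\subsection{Definitions}\label{sec:def}

Let $U$ be a smooth connected complex algebraic variety. Consider the admissible variations of mixed $\Q$-Hodge structure on $U$ whose weight graded quotients are sums of the constant variations $\Q(n)$. They form a Tannakian category, which is equivalent to the category of finite-dimensional graded comodules over a graded Lie coalgebra
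$$\L(U)=\bigoplus_{n\geq1}\L_n(U),\qquad \L_1(U)=\O(U)^\times\otimes\Q$$
(see \cite{BD,Gon01}). Denote the cobracket by $\delta$ and the class of a unit $y$ by $\log y$. Any multiple polylogarithm of rational functions gives an element of $\L(U)$ for $U$ small enough. The elements of $\L(\mathrm{pt})\subset\L(U)$ are called \emph{constant}.

A unit $u\in\O(U)^\times$ is called \emph{exceptional} if $1-u$ is a unit too. For such $u$ there are the classical polylogarithms $\Li_n(u)\in\L_n(U)$, which satisfy
$$\Li_1(u)=-\log(1-u),\qquad\delta\Li_n(u)=\Li_{n-1}(u)\wedge\log u.$$

\begin{definition}
For $n\geq2$ let $\K_n(U)$ be the kernel of $\ol\delta\colon\L_n(U)\to\Lambda^2\L_{\geq2}(U)$. Let $\B_n(U)\subset\K_n(U)$ be the span of the elements $\Li_n(u)$, where $u$ runs over the non-constant exceptional units.
\end{definition}

Set $V=(\O(U)^\times/\C^\times)\otimes\Q$. This vector space is finite-dimensional. Let $\g$ be the graded Lie algebra dual to $\L(U)$, so that $\g_n=\Hom_\Q(\L_n(U),\C)$, and let $\p\subset\g$ be the annihilator of $\L(\mathrm{pt})$. This is an ideal, and $\p_1=\Hom(V,\C)$. We choose the sign of the bracket in such a way that
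\begin{equation}\label{eq:li}
\begin{split}
\langle\Li_2(u),[\lambda,\mu]\rangle&=\mu(u)\lambda(1-u)-\lambda(u)\mu(1-u),\\
\langle\Li_{n+1}(u),[\lambda,m]\rangle&=\lambda(u)\langle\Li_n(u),m\rangle
\end{split}
\end{equation}
for $\lambda,\mu\in\g_1$, $m\in\g_n$ and $n\geq2$.

\subsection{Main results}

\begin{theorem}\label{th:main}
Let $U$ be a smooth connected complex variety. There is an integer $n_0$ such that for all $n\geq n_0$ we have
$$\K_n(U)=\B_n(U)+\K_n(\mathrm{pt}).$$
\end{theorem}

The elements of $\K_n(U)$ are not assumed to be multiple polylogarithms. Note also that the classical polylogarithms which occur have no singularities on $U$.

\begin{remark}
The closest earlier results describe the metabelian quotient of $\pi_1(U)$ in large degree; see \cite{CS} for pure braid groups and \cite{CSch} for a class of $1$-formal groups. They use only the topology of $U$. This is not enough for Theorem \ref{th:main}: for $\mathbb P^1$ minus $r+1\geq 3$ points the metabelian quotient has dimension of order $n^{r-1}$ in degree $n$. We have to use that the terms of $\ol\delta$ with a constant factor vanish as well.
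\end{remark}

\subsubsection{A characterization of classical polylogarithms}
For $\lambda\in\Hom(V,\Q)$ and $n\geq2$ define the derivative $\partial_\lambda\colon\K_{n+1}(U)\to\K_n(U)$ by $\langle\partial_\lambda\Phi,m\rangle=\langle\Phi,[\lambda,m]\rangle$. Call $\Phi\in\K_n(U)$ \emph{infinitely integrable} if for every $k$ it is, modulo constants, a sum of $k$-fold derivatives of elements of $\K_{n+k}(U)$.

\begin{corollary}\label{cor:int}
Let $n\geq2$ be arbitrary. An element of $\K_n(U)$ lies in $\B_n(U)+\K_n(\mathrm{pt})$ if and only if it is infinitely integrable.
\end{corollary}

So, modulo constants, Conjecture \ref{conj}(a) for $\C(U)$ says exactly that every element of $\K_n(U')$, with $U'\subset U$ open, becomes infinitely integrable on some smaller open subset.

\subsubsection{Products of classical polylogarithms}

\begin{theorem}\label{th:roots}
Let $a,b\geq2$ and let $x,y$ be the coordinates on $T=\mathbb G_m^2$. There is an open subset $T^\circ\subset T$, the complement of finitely many torsion translates of one-dimensional subtori, and an element $\Phi\in\L_{a+b}(T^\circ)$ such that
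$$\ol\delta\Phi=\Li_a(x)\wedge\Li_b(y).$$
\end{theorem}

By pull-back, the same holds on a Zariski open subset of any variety, for any two multiplicatively independent rational functions. The element given by \cite{CGRR} is defined only on a cover of $T^\circ$. Our $\Phi$ becomes a combination of multiple polylogarithms on a cover; we do not claim that their arguments can be chosen rational.

\subsection{The outline of the paper}

Modulo constants, the elements of $\K_n(U)$ are functionals on a finitely generated graded module $M$ over the ring of polynomial functions on $V\otimes\C$. This module is introduced in Section \ref{sec:module}. An exceptional unit $u$ gives a quotient of $M$ supported on the line spanned by $u$. Theorem \ref{th:main} says that away from the origin $M$ consists of nothing else.

To prove this, we restrict the single-valued period matrix of Section \ref{sec:sv} to an arbitrary line $\C v$ and form a generating series over all the weights. In Section \ref{sec:mero} we show that this series is a meromorphic function of its variable $t$, and that it can have a pole only when $tv$ is the class of a unit. In Section \ref{sec:poles} we compute the same function near the boundary of $U$ and find that it does have poles. Its residues force the restriction of $M$ to the line to come from classical polylogarithms. In Section \ref{sec:reduced} we show that $M$ has no nilpotent thickening. The proof is finished in Section \ref{sec:proof_main}.

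The proof of Theorem \ref{th:roots} is independent of Section \ref{sec:gen}. As in \cite{CGRR,CRR}, the question is translated into a question about modular symbols. The new difficulty is that without roots only some pairs of lines may be used. It is resolved in Section \ref{sec:farey} by a variant of the Euclidean algorithm.

\subsection{Conventions}

The group $V_\C=V\otimes\C$ is written additively. We fix units $y_1,\dots,y_r$ forming a basis of $V$, and denote by $\lambda_i\in\p_1$ the dual basis. For $w\in V_\C$ set $\dlog w=\sum\lambda_i(w)\dlog y_i$. If $w\neq0$, this form has a non-zero residue along some boundary divisor of a smooth compactification of $U$. In particular it is not exact.

\section{Preliminary results}

\subsection{The module $M$}\label{sec:module}

\begin{lemma}\label{lem:gen}
The Lie algebra $\p$ is generated by $\p_1$. In particular, if $\Phi\in\L_n(U)$, $n\geq2$ and $\delta\Phi=0$, then $\Phi$ is constant.
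\end{lemma}

\begin{proof}
By the theorem of R. Hain and S. Zucker \cite{HZ}, admissible unipotent variations on $U$ are the same as mixed Hodge representations of the Malcev Lie algebra of $\pi_1(U,p)$. Hence $\p$ is the complexified associated graded of the largest Hodge--Tate quotient of this Lie algebra. The associated graded of the Malcev algebra is generated by $\mathrm{gr}^WH_1(U)$, which has weights $-1$ and $-2$. The part of weight $-1$ maps to zero in a Hodge--Tate quotient. This proves the first statement. If $\delta\Phi=0$, then $\Phi$ vanishes on $[\g,\g]\supset\p_n$, so it is constant.
\end{proof}

\begin{definition}
Set $M=\p_{\geq2}/[\g_{\geq2},\p_{\geq2}]$ and $S=\mathrm{Sym}(\p_1)$.
\end{definition}

The Lie algebra $\g$ acts on $M$ through its abelian quotient $\g_1$. In particular $M$ is a graded $S$-module. By Lemma \ref{lem:gen} it is generated by the brackets $[\lambda_i,\lambda_j]$. An element $\Phi\in\K_n(U)$ vanishes on $[\g_{\geq2},\g_{\geq2}]$ and so defines a functional on $M_n$. This functional is zero if and only if $\Phi$ is constant.

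\begin{lemma}\label{lem:descent}
Let $\pi\colon\widetilde U\to U$ be a finite \'etale Galois cover with group $G$. The map $\pi^*\colon\L(U)\to\L(\widetilde U)$ is injective. Its image contains any graded subcoalgebra on which $G$ acts trivially.
\end{lemma}

\begin{proof}
The dual map of Lie algebras is surjective on $\p_1$ and on $\g/\p$, hence surjective by Lemma \ref{lem:gen}. Now take a finite-dimensional comodule over a subcoalgebra fixed by $G$, and let $\mathcal V$ be the corresponding variation. For each $\gamma\in G$ there is an isomorphism $\gamma^*\mathcal V\cong\mathcal V$ inducing the identity on $\mathrm{gr}^W$. Such an isomorphism is unique, so these isomorphisms form a descent datum. Thus $\mathcal V$ comes from a variation on $U$ with constant graded quotients, and its matrix coefficients come from $\L(U)$.
\end{proof}

\subsection{Single-valued periods}\label{sec:sv}

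We recall a construction from \cite{BD}. Set
$$\omega=\sum_i\lambda_i\dlog y_i,\qquad\ol\omega=\sum_i\lambda_i\dlog\ol y_i.$$
Let $R$ be a finite-dimensional graded comodule. The splitting $\bigoplus F^{-n}\cap W_{-2n}$ identifies the holomorphic bundle of the corresponding variation with $R\otimes\O$. By Griffiths transversality, the horizontal sections are the solutions of $d\sigma=\omega\sigma$. Let $\Pi$ be the matrix formed by a basis of rational horizontal sections, and let $\varepsilon$ act on $R_n$ by $(-1)^n$. Then $g=\Pi\,\ol\Pi{}^{-1}\varepsilon$ does not depend on the basis. It is a single-valued real-analytic function on $U$, and
\begin{equation}\label{eq:g}
dg=\omega g+g\,\ol\omega.
\end{equation}
The operator $g(p)$ is unipotent and is compatible with morphisms and tensor products. So it is the exponential of an element of $\prod\g_n$. Looking at Kummer extensions, we see that the component of degree one of this element is the functional $y\mapsto\log|y(p)|^2$. We write this functional as
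$$\rho(p)=\rho_0+\sum_i\lambda_i\log|y_i(p)|^2,$$
where $\rho_0\in\g_1$ does not depend on $p$.

\begin{lemma}\label{lem:ode}
Let $s$ be one of the $\lambda_i$. There are single-valued real-analytic functions $F_n\colon U\to M_n$, $n\geq2$, such that the formal series $F=\sum t^{n-2}F_n$ satisfies
\begin{equation}\label{eq:ode}
dF=t\,\omega F+[\omega,s]+e^{t\rho}[\ol\omega,s].
\end{equation}
\end{lemma}

\begin{proof}
The subspace $\C s\oplus M$ of $\p/[\g_{\geq2},\p_{\geq2}]$ is stable under the adjoint action of $\g$ and is defined over $\Q$. Apply the construction above to its finite-dimensional truncations, and write $gs=s+\sum F_n$. On $M$ the operator $g$ acts as $e^\rho$. So (\ref{eq:g}) gives (\ref{eq:ode}) with $t=1$. The variable $t$ only records the grading.
\end{proof}

\subsection{Lemma about Farey graphs}\label{sec:farey}

This section is needed only for Theorem \ref{th:roots}. Let $N\geq1$ and $\psi\in\Z^2$. A pair of independent vectors $\chi,\chi'\in\Z^2$ is called \emph{$(N,\psi)$-admissible} if $\psi+N\Z^2\subset\Z\chi+\Z\chi'$.

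\begin{lemma}\label{lem:farey}
For any $j\geq1$ there is $N$ with the following property. Let $\psi\in\Z^2$, and for every line $\ell\subset\Q^2$ let $\varphi_\ell$ be a binary form of degree $j$. Assume that $\varphi_\ell-\varphi_{\ell'}$ vanishes on $\ell$ and on $\ell'$ whenever these lines are spanned by an $(N,\psi)$-admissible pair. Then all the $\varphi_\ell$ are equal.
\end{lemma}

\begin{proof}
Choose an integer $q\geq2$ and then an integer $K$ such that
$$\frac q2\log2>j\log(2q^{2j}),\qquad\frac{2\log_2q}{K}\log q!\leq\frac q2\log2.$$
Set $N=\prod_{p\leq q}p^K$, the product being over primes. After a change of basis we have $\psi\in\Z\oplus0$. Then for $m\mid N$ any basis of $\Lambda_m=\Z\oplus m\Z$ is admissible; we call the two lines spanned by such a basis \emph{adjacent}. Write $\varphi_\chi$ for $\varphi_{\Q\chi}$. Subtracting a fixed form, we may assume that $\varphi_{(1,0)}=0$.

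For a primitive vector $\chi=(a,b)$ set $D=\gcd(b,N)$ and $k_p=\ord_pD$. Define the height of $\chi$ by
$$H(\chi)=|b|\prod_{p\leq q}p^{-h(k_p)},\qquad h(k)=k-\frac{k^2}{2K}.$$
The set of heights is well ordered. We prove that $\varphi_\chi=0$ by induction on $H(\chi)$. We may assume that $b=Db_0>0$.

\emph{Step 1: the neighbours of $\chi$.} Choose $a',b'$ with $ab'-a'b_0=1$. For $z\in\Z$ set
$$A_z=a'+za,\quad B_z=b'+zb_0,\quad c_z=\gcd(A_z,D),\quad u_z=\gcd(B_z,N/D).$$
The integers $A_z$ and $B_z$ are coprime. So the vector $\chi_z=(A_z,DB_z)/c_z$ is primitive, and the greatest common divisor of its second coordinate with $N$ is $Du_z/c_z$. The vectors $\chi,\chi_z$ form a basis of $\Lambda_{D/c_z}$. With $\theta=-b'/b_0$ we get
$$H(\chi_z)=H(\chi)\,|z-\theta|\,e^{-w(z)},$$
$$w(z)=\sum_{p\leq q}\log p\left(\sum_{i=1}^{\ord_pu_z}\Big(1-\frac{2k_p+2i-1}{2K}\Big)+\sum_{i=1}^{\ord_pc_z}\frac{2k_p-2i+1}{2K}\right).$$
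All the terms of the inner sums lie between $0$ and $1$, so $w(z)\leq\log(u_zc_z)$.

\emph{Step 2: averaging.} Let $z$ run over the $q$ integers nearest to $\theta$. Fix a prime power $p^i\leq q$. If $k_p+i\leq K$, then $p\nmid b_0$, and $p^i\mid u_z$ for at least $\lfloor q/p^i\rfloor$ values of $z$. Otherwise $1-(2k_p+2i-1)/(2K)<0$. Similarly, if $i\leq k_p$, then $p\nmid a$, and $p^i\mid c_z$ for at least $\lfloor q/p^i\rfloor$ values of $z$. Otherwise $(2k_p-2i+1)/(2K)<0$. The sum of these two expressions is $1-(2i-1)/K$. By Legendre's formula for $q!$ we get
$$\sum_zw(z)\geq\Big(1-\frac{2\log_2q}K\Big)\log q!\geq\log q!-\frac q2\log2.$$
Set $\gamma(z)=w(z)-\log\max(|z-\theta|,1/2)$. The $i$-th nearest integer is at distance at most $i/2$ from $\theta$. Therefore
\begin{equation}\label{eq:gain}
\sum_z\gamma(z)\geq\frac q2\log2.
\end{equation}

\emph{Step 3: conclusion.} Call $z$ good if $\gamma(z)>0$. For good $z$ we have $H(\chi_z)<H(\chi)$. So $\varphi_{\chi_z}=0$, and $\varphi_\chi$ vanishes at $\chi_z$. If there are more than $j$ good values, then $\varphi_\chi=0$.

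Otherwise (\ref{eq:gain}) gives a good $z$ with $\gamma(z)>\log(2q^{2j})$. Then one of the numbers $u_z,c_z$ exceeds $q^j$. Its prime factors are at most $q$, so it has more than $j$ divisors. If $d\mid u_z$, the vector $\chi_z+d\chi$ forms a basis of $\Lambda_{D/c_z}$ with $\chi$ and a basis of $\Lambda_{dD/c_z}$ with $\chi_z$. If $d\mid c_z$, the vector $\chi+d\chi_z$ forms a basis of $\Lambda_{dD/c_z}$ with $\chi$ and a basis of $\Lambda_{D/c_z}$ with $\chi_z$. So more than $j$ lines $\ell$ are adjacent both to $\Q\chi$ and to $\Q\chi_z$. On each of them $\varphi_\chi=\varphi_\ell=\varphi_{\chi_z}=0$. Hence $\varphi_\chi=0$.
\end{proof}

\section{The generating function}\label{sec:gen}

In this section $s$ is one of the $\lambda_i$, and $M'=M/(s-1)M$. The maximal ideals of $S/(s-1)$ are the ideals $\m_v$ of the points $v\in V_\C$ with $s(v)=1$. Fix such a point and set
$$\xi=\dlog v,\qquad P_1=M'/\m_vM',\qquad P_2=M'/\m_v^2M'.$$
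These spaces are finite-dimensional, and $\g_1$ acts on them by commuting operators. Our goal is to describe $P_1$ and to prove that $P_2=P_1$.

\subsection{Meromorphic continuation}\label{sec:mero}

From now on $F$ denotes the image in $P_2[[t]]$ of the series from Lemma \ref{lem:ode}. For a functional $\varphi$ on $P_2$ we write $F^\varphi=\varphi(F)$.

\begin{lemma}\label{lem:mero}
The series $F$ is the Taylor series of a meromorphic function of $t\in\C$ which satisfies (\ref{eq:ode}). If $t_0$ is a pole, then $t_0v$ is the class of a unit. If $\varphi$ factors through $P_1$, the poles of $F^\varphi$ are simple.
\end{lemma}

\begin{proof}
Integrating (\ref{eq:ode}) along a path $\gamma$ from $p$ to $p'$, we get
\begin{equation}\label{eq:path}
F(p')=e^{tN_\gamma}F(p)+E_\gamma(t),\qquad N_\gamma=\int_\gamma\omega,
\end{equation}
where $E_\gamma$ is an entire function. The only eigenvalue of $N_\gamma$ on $P_2$ is $\int_\gamma\xi$, and on $P_1$ this operator is scalar. Since $\xi$ is not exact, there is a loop $\gamma$ at $p$ with $\int_\gamma\xi\neq0$. For any such loop
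$$F(p)=(1-e^{tN_\gamma})^{-1}E_\gamma(t).$$
This proves the first and the last statements. By (\ref{eq:path}) the poles do not depend on $p$, and the Laurent coefficients of $F$ are real-analytic in $p$.

If $t_0$ is a pole, the same formula shows that all the periods of $t_0\xi$ lie in $2\pi i\Z$. So $\exp(t_0\int\xi)$ is single-valued. It has moderate growth at the boundary and hence is an algebraic unit. Its class is $t_0v$.
\end{proof}

\subsection{The poles of the generating function}\label{sec:poles}

For $\varphi\in P_1^*$ define $w_\varphi\in V_\C$ by $\lambda(w_\varphi)=\varphi([\lambda,s])$, $\lambda\in\p_1$. Clearly $s(w_\varphi)=0$. The Jacobi identity gives
$$s\cdot[\lambda,\mu]=\mu\cdot[\lambda,s]-\lambda\cdot[\mu,s].$$
So the elements $[\lambda,s]$ span $P_1$, and the map $\varphi\mapsto w_\varphi$ is injective.

Let $u$ be a non-constant exceptional unit whose class lies in $\C v$. By (\ref{eq:li}), the functional $\varphi_u$ equal to $s(u)^{1-n}\Li_n(u)$ on $M_n$ factors through $P_1$, and
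\begin{equation}\label{eq:wu}
\dlog w_{\varphi_u}\equiv\dlog(1-u)\pmod{\C\xi}.
\end{equation}

\begin{proposition}\label{prop:fibre}
Assume that $P_1\neq0$. Then there is a unit $f$ such that $v=f/\kappa$, where $\kappa=s(f)$, and the following statements hold.
\begin{enumerate}
\item The space $P_1^*$ has a basis consisting of the functionals $\varphi_{cf}$, where $c\in\C^\times$ runs over the constants for which $cf$ is exceptional.
\item For any $k\geq1$ we have $\Res_{t=k\kappa}F^{\varphi_{cf}}=\kappa\,c^kf^k$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\varphi\in P_1^*$ be non-zero and $w=w_\varphi$. Equation (\ref{eq:ode}) gives
\begin{equation}\label{eq:scalar}
dF^\varphi=t\,\xi F^\varphi+\dlog w+\prod_i|y_i|^{2t\lambda_i(v)}\cdot\eta_t,
\end{equation}
where $\eta_t=\varphi(e^{t\rho_0}[\ol\omega,s])$ is a combination of the forms $\dlog\ol y_i$ whose coefficients are entire functions of $t$.

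\emph{Step 1: the solution near the boundary.} Let $\ol U$ be a smooth compactification of $U$, and let $D$ be a boundary divisor along which $\xi$ has a residue $\alpha\neq0$. Near a general point of $D$ the function $z=\exp(\alpha^{-1}\int\xi)$ is a holomorphic equation of $D$, and $\xi=\alpha\,dz/z$. Let $\Delta$ be any small disc transversal to $D$ near this point. Then $z$ is a coordinate on $\Delta$. On $\Delta$ the last two terms of (\ref{eq:scalar}) have the form
$$\sum_{m\geq0}a_mz^m\frac{dz}z\qquad\text{and}\qquad|z|^{2\alpha t}\sum_{m\geq0}b_m(t)\,\ol z^m\frac{d\ol z}{\ol z},$$
where the $b_m$ are entire. For $\alpha t\notin\Z$ the homogeneous equation has no non-zero single-valued solutions on the punctured disc. Therefore
$$F^\varphi|_\Delta=\sum_{m\geq0}\frac{a_mz^m}{m-\alpha t}+|z|^{2\alpha t}\sum_{m\geq0}\frac{b_m(t)\,\ol z^m}{m+\alpha t}.$$
In particular, for $m\geq1$ we have
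\begin{equation}\label{eq:res}
\Res_{t=m/\alpha}F^\varphi|_\Delta=-\frac{a_m}\alpha z^m.
\end{equation}

\emph{Step 2: the line $\C v$ is rational.} Suppose that $F^\varphi$ has no non-zero poles. By (\ref{eq:res}) the form $\dlog w-(a_0/\alpha)\xi$ vanishes on all the discs $\Delta$. Here $a_0$ is the residue of $\dlog w$ along $D$, so it does not depend on $\Delta$. Thus this form is zero and $w\in\C v$. Since $s(w)=0$, we get $w=0$, which is a contradiction.

So $F$ has a non-zero pole, and by Lemma \ref{lem:mero} the line $\C v$ contains a non-constant unit. Let $f$ be a unit whose class generates the intersection of this line with the lattice $\O(U)^\times/\C^\times$. Then $v=f/\kappa$, and all the poles of $F$ lie in $\kappa\Z$.

\emph{Step 3: $w$ depends only on $f$.} Let $k\geq1$. By (\ref{eq:scalar}), the residue $R$ of $F^\varphi$ at $t=k\kappa$ satisfies $dR=kR\dlog f$ on the whole of $U$. So $R=-\kappa r_kf^k$ for some constant $r_k$.

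Choose $\ol U$ in such a way that $f$ extends to a morphism $\ol U\to\mathbb P^1$. Let $D$ be any component of $f^{-1}(0)$ and let $e$ be its multiplicity. Then $\alpha=e/\kappa$, and we can normalize $z$ by $z^e=f$. Formula (\ref{eq:res}) shows that $a_m=0$ if $e\nmid m$, and that $a_{ek}=er_k$. This holds for every disc $\Delta$. So near a general point of $D$ we have
$$\dlog w=\Big(\frac{a_0}e+\sum_{k\geq1}r_kf^k\Big)\dlog f.$$
The essential point is that the $r_k$ do not depend on $D$.

It follows that $\dlog w=h\dlog f$ for a rational function $h$ with $dh\wedge df=0$. Let $\ol U\to B\to\mathbb P^1$ be the Stein factorization of $f$. Then $h\in\C(B)$, and near every point of $B$ over $0$ the function $h$ differs from $\sum r_kf^k$ by a constant. Hence $h-\mathrm{Tr}_{B/\mathbb P^1}(h)/\deg(B/\mathbb P^1)$ is constant, and $h\in\C(f)$.

So $\dlog w$ is the pull-back under $f$ of a rational form on $\mathbb P^1$. The form $\dlog w$ is regular on $U$ and has logarithmic poles. Consequently
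$$\dlog w=n_0\dlog f+\sum_cn_c\dlog(1-cf),$$
where all the units $cf$ are exceptional. By (\ref{eq:wu}), the vector corresponding to the functional $\varphi-\sum n_c\varphi_{cf}$ lies in $\C v$. It is killed by $s$, so it is zero, and $\varphi=\sum n_c\varphi_{cf}$. Formula (\ref{eq:wu}) also shows that the $\varphi_{cf}$ are linearly independent, and that for $\varphi=\varphi_{cf}$ we have $r_k=-c^k$. This proves both items.
\end{proof}

\subsection{The first infinitesimal neighbourhood}\label{sec:reduced}

\begin{proposition}\label{prop:reduced}
The projection $P_2\to P_1$ is an isomorphism.
\end{proposition}

\begin{proof}
If $P_1=0$, then $P_2=0$. Otherwise we use the notation of Proposition \ref{prop:fibre}. Let $\psi\in P_2^*$. For $\lambda\in\p_1$ the functional $m\mapsto\psi((\lambda-\lambda(v))m)$ factors through $P_1$. So there are vectors $Y_c\in V_\C$ such that
$$\psi(\lambda m)=\lambda(v)\psi(m)+\sum_c\lambda(Y_c)\varphi_{cf}(m).$$
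As $s$ acts by the identity, we have $s(Y_c)=0$. We need to show that all the $Y_c$ vanish. Equation (\ref{eq:ode}) gives
$$dF^\psi=t\,\xi F^\psi+t\sum_cF^{\varphi_{cf}}\dlog Y_c+(\text{an entire function of }t).$$
Fix $k\geq1$ and let $\sum_{i\geq1}C_i(t-k\kappa)^{-i}$ be the principal part of $f^{-k}F^\psi$ at $t=k\kappa$. The $C_i$ are single-valued functions on $U$. By item (2) of Proposition \ref{prop:fibre},
$$dC_1=C_2\,\xi+k\kappa^2\sum_cc^k\dlog Y_c,\qquad dC_i=C_{i+1}\,\xi\quad(i\geq2).$$
If the last non-zero coefficient $C_i$ had $i\geq3$, it would be a constant and $\xi$ would be exact. So $C_3=0$ and $C_2$ is a constant. Now the first equation implies
$$C_2\,v+k\kappa^2\sum_cc^kY_c=0.$$
Applying $s$, we get $C_2=0$. Thus $\sum_cc^kY_c=0$ for all $k\geq1$. The numbers $c$ are distinct and non-zero, so $Y_c=0$.
\end{proof}

\section{The proofs of the main results}

\subsection{The proof of Theorem \ref{th:main}}\label{sec:proof_main}

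Let $J_n\subset M_n$ be the common kernel of the functionals $\Li_n(u)$ for all non-constant exceptional units $u$. By (\ref{eq:li}), the sum $J=\bigoplus J_n$ is an $S$-submodule of $M$.

Take $m\in J_n$, and let $s$ be one of the $\lambda_i$. By Proposition \ref{prop:reduced} and Nakayama's lemma, the localization of $M'=M/(s-1)M$ at any maximal ideal $\m_v$ is equal to $M'/\m_vM'$. By Proposition \ref{prop:fibre}, the image of $m$ in this space is zero. Hence $m\in(s-1)M$. Since $m$ is homogeneous, it is annihilated by a power of $s$.

The module $J$ is finitely generated, because $M$ is. We have shown that each of its elements is annihilated by a power of each $\lambda_i$. So $J$ is finite-dimensional, and $J_n=0$ for all $n\geq n_0$ for some $n_0$. For such $n$ the functionals $\Li_n(u)$ span $M_n^*$.

Let $\Phi\in\K_n(U)$. Its restriction to $\p_n$ is a linear combination of the restrictions of the $\Li_n(u)$. All these functionals are defined over $\Q$, so the coefficients can be chosen rational. The difference between $\Phi$ and this combination vanishes on $\p_n$ and has zero truncated cobracket. Therefore it lies in $\K_n(\mathrm{pt})$. \qed

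\subsection{The proof of Corollary \ref{cor:int}}

By (\ref{eq:li}) we have $\partial_\lambda\Li_{n+1}(u)=\lambda(u)\Li_n(u)$. For non-constant $u$ we can choose $\lambda$ with $\lambda(u)=1$. So the elements of $\B_n(U)$ are infinitely integrable. Conversely, take $k\geq1$ with $n+k\geq n_0$. The operators $\partial_\lambda$ annihilate constants. So by Theorem \ref{th:main} all the $k$-fold derivatives of elements of $\K_{n+k}(U)$ lie in $\B_n(U)$. \qed

\subsection{The proof of Theorem \ref{th:roots}}

Set
$$\Li(y|t)=\frac12\log y+\sum_{n\geq1}\Li_n(y)\,t^{n-1}.$$
The cobracket formula, the inversion relation and the distribution relations take the form
\begin{equation}\label{eq:dist}
\begin{gathered}
\delta\Li(y|t)=t\Li(y|t)\wedge\log y,\\
\Li(y^{-1}|-t)=\Li(y|t),\qquad\Li(y^m|t/m)=\sum_{\zeta^m=1}\Li(\zeta y|t).
\end{gathered}
\end{equation}

We use the correlators $\Cor(x_0,\dots,x_n)\in\L_n$ of \cite{Gon19}; see also \cite{GR,CMRR}. They are cyclically symmetric and satisfy the shuffle relations. We have $\Cor(x_0,x_1)=\log(x_1-x_0)$ for $x_0\neq x_1$, and $\Cor(0,0)=0$. In weight $n\geq2$ they are invariant under affine transformations, $\Cor(x,0,\dots,0)=0$ and $\Cor(1,0,\dots,0,y)=-\Li_n(y)$. Their cobracket is
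\begin{equation}\label{eq:cor}
\delta\Cor(x_0,\dots,x_n)=\sum_{\rm cyc}\sum_{i=1}^{n-1}\Cor(x_0,x_1,\dots,x_i)\wedge\Cor(x_0,x_{i+1},\dots,x_n).
\end{equation}
The next lemma is a form of Goncharov's formula for the cobracket in depth two \cite{Gon01}. The indices are taken modulo $3$.

\begin{lemma}\label{lem:triangle}
Let $y_0,y_1,y_2$ be exceptional units with $y_0y_1y_2=1$, and let $\nu=\sum t_i\log y_i$. There is a power series $Z$ in $t_0,t_1,t_2$, whose part of degree $j$ has coefficients in $\L_{j+2}$, such that
$$\delta Z=Z\wedge\nu+\sum_i\Li(y_i|t_i-t_{i+1})\wedge\Li(y_{i-1}|t_{i-1}-t_{i+1})-\frac14\log y_0\wedge\log y_1.$$
\end{lemma}

\begin{proof}
Write $y_i=x_{i+1}/x_i$, and let $0^j$ denote a string of $j$ zeros. Set
$$Z_0=\sum\Cor(x_0,0^{j_0},x_1,0^{j_1},x_2,0^{j_2})\,t_0^{j_0}t_1^{j_1}t_2^{j_2},$$
$$G_i^\pm=\sum\Cor(x_i,0^j,x_{i+1},0^{j'})\,t_i^j\,t_{i\pm1}^{j'},\qquad L_i^\pm=\Li(y_i|t_i-t_{i\pm1}).$$
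The shuffle relation with a single zero shows that $G_i^\pm$ depends only on $t_i-t_{i\pm1}$. Hence $G_i^\pm=-L_i^\pm+\frac12\log(x_ix_{i+1})$. Formula (\ref{eq:cor}) gives
$$\delta Z_0=Z_0\wedge\nu+\sum_iG_i^+\wedge G_{i-1}^-+\sum_i\log x_{i-1}\wedge(G_i^+-G_i^-).$$
The first two terms collect the summands of (\ref{eq:cor}) in which the repeated entry is one of the $x_i$. The last term collects those in which it is a zero. Substituting the expression for $G_i^\pm$, we get
\begin{multline*}
\delta Z_0-Z_0\wedge\nu=\sum_iL_i^+\wedge L_{i-1}^--\frac14\log y_0\wedge\log y_1\\
-\frac12\sum_i\left(L_i^+\wedge\log y_{i-1}+L_i^-\wedge\log y_{i+1}\right).
\end{multline*}
By (\ref{eq:dist}), the power series $Q_i=(L_i^+-L_i^-)/(t_{i-1}-t_{i+1})$ satisfies
$$\delta Q_i-Q_i\wedge\nu=-L_i^+\wedge\log y_{i-1}-L_i^-\wedge\log y_{i+1}.$$
So we can take $Z=Z_0-\frac12\sum Q_i$.
\end{proof}

Choose a compatible system of roots of $x$ and $y$. A vector $\chi=(m,m')\in\Q^2$ then gives the monomial $\mathbf x^\chi=x^my^{m'}$ on a cover of $T$. For the moment we work in the direct limit of the coalgebras $\L\otimes\C$ over all such covers, with finitely many torsion translates of one-dimensional subtori removed. We consider power series in a variable vector $\nu=(\nu_1,\nu_2)$, and also write $\nu$ for $\nu_1\log x+\nu_2\log y$.

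Let $\mathcal S$ be the space of functions $\Q^2\to\C$ which are supported on some lattice and are periodic with respect to some lattice. For distinct lines $\ell,\ell'$ we define a linear map $E_{\ell,\ell'}$ on $\mathcal S$. Let $\chi\in\ell$ and $\chi'\in\ell'$ be non-zero, and let $\tau$ be a character of finite order of $\Z\chi+\Z\chi'$, extended by zero. Set
$$E_{\ell,\ell'}(\tau)=\frac{\Li(\tau(\chi)\mathbf x^\chi|t)\wedge\Li(\tau(\chi')\mathbf x^{\chi'}|t')}{|\det(\chi,\chi')|},\qquad\text{where }\nu=t\chi+t'\chi'.$$
For a fixed lattice the characters form a basis of the periodic functions on it. By (\ref{eq:dist}), this definition is compatible with replacing $\chi$ or $\chi'$ by a multiple. So $E_{\ell,\ell'}$ is well defined, and $E_{\ell',\ell}=-E_{\ell,\ell'}$.

Let $\ell_0,\ell_1,\ell_2$ be distinct lines and $\phi\in\mathcal S$. Choose $\chi_i\in\ell_i$ with $\chi_0+\chi_1+\chi_2=0$ which generate a lattice containing the support of $\phi$. Expand $\phi$ in characters $\tau$ of this lattice, and apply Lemma \ref{lem:triangle} to $y_i=\tau(\chi_i)\mathbf x^{\chi_i}$ with $t_2=0$. We obtain a power series $Z$ and a constant $c$ such that
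\begin{equation}\label{eq:triangle}
\delta Z=Z\wedge\nu+(E_{\ell_0,\ell_1}+E_{\ell_1,\ell_2}+E_{\ell_2,\ell_0})(\phi)+c\log x\wedge\log y.
\end{equation}

Now set $j=a+b-2$ and take $N$ from Lemma \ref{lem:farey}. We apply functionals on the binary forms of degree $j$ to a power series by taking its part of degree $j$. Let $P$ be the coefficient of $\nu_1^{a-1}\nu_2^{b-1}$, and let $\mathrm{ev}_\chi$ be the evaluation at $\nu=\chi$.

Consider the space spanned by the symbols $[\ell,\ell']=-[\ell',\ell]$. Its quotient by the triangles $[\ell_0,\ell_1]+[\ell_1,\ell_2]+[\ell_2,\ell_0]$ is the space of divisors of degree zero on $\mathbb P^1(\Q)$. So Lemma \ref{lem:farey} is dual to the following statement. For any $\psi\in\Z^2/N\Z^2$ there is an identity
\begin{equation}\label{eq:cycle}
[\ell_x,\ell_y]\otimes P-\sum_\alpha n_\alpha[\Q\chi_\alpha,\Q\chi'_\alpha]\otimes\mathrm{ev}_{\chi_\alpha}=\sum_\beta\Delta_\beta\otimes P_\beta.
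\end{equation}
Here $\ell_x,\ell_y$ are the coordinate axes, the pairs $\chi_\alpha,\chi'_\alpha$ are $(N,\psi)$-admissible, the $\Delta_\beta$ are triangles and the $P_\beta$ are functionals.

Let $\phi_\psi$ be the indicator function of $\psi+N\Z^2$, and let $Z_{\psi,\beta}$ be the series from (\ref{eq:triangle}) for $\Delta_\beta$ and $\phi_\psi$. For a monomial $R$ in $\nu_1,\nu_2$ set
$$\Phi_R=\sum_\psi\sum_\beta P_\beta(R\,Z_{\psi,\beta}).$$
This element has weight $j+2-\deg R$, and it is zero if $\deg R>j$. From (\ref{eq:triangle}) and (\ref{eq:cycle}) we get
\begin{equation}\label{eq:final}
\delta\Phi_R=\Phi_{\nu_1R}\wedge\log x+\Phi_{\nu_2R}\wedge\log y+\Omega_R,
\end{equation}
\begin{multline*}
\Omega_R=P\big(R\,\Li(x|\nu_1)\wedge\Li(y|\nu_2)\big)\\
-\sum_{\psi,\alpha}n_\alpha\,\mathrm{ev}_{\chi_\alpha}\big(R\,E_{\Q\chi_\alpha,\Q\chi'_\alpha}(\phi_\psi)\big)+c_R\log x\wedge\log y,
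\end{multline*}
where $c_R=0$ unless $\deg R=j$.

By admissibility, the function $\phi_\psi$ is supported on $\Z\chi_\alpha+\Z\chi'_\alpha\subset\Z^2$. So $\Omega_R$ involves no roots of $x$ and $y$. For $R=1$, the evaluation at $\chi_\alpha$ sets $t'=0$, so each term of the sum over $\psi,\alpha$ has a factor of weight one. Hence
$$\ol\delta\Phi_1=\Li_a(x)\wedge\Li_b(y).$$
Applying a $\Q$-linear retraction $\C\to\Q$ to the coefficients, we may assume that all the $\Phi_R$ and $\Omega_R$ have rational coefficients.

It remains to descend $\Phi_1$. Choose $T^\circ$ and a Kummer cover of it, with Galois group $G$, such that the $\Omega_R$ are defined on $T^\circ$ and the $\Phi_R$ are defined on the cover. We prove that $\Phi_R$ is $G$-invariant by descending induction on $\deg R$. By (\ref{eq:final}) and the induction hypothesis, the element $\gamma^*\Phi_R-\Phi_R$ has zero cobracket for any $\gamma\in G$. By Lemma \ref{lem:gen} it is constant. So $\gamma\mapsto\gamma^*\Phi_R-\Phi_R$ is a homomorphism from a finite group to a $\Q$-vector space, and it vanishes.

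Thus the $\Phi_R$ together with $\L(T^\circ)$ span a subcoalgebra on which $G$ acts trivially. By Lemma \ref{lem:descent} the element $\Phi=\Phi_1$ lies in $\L(T^\circ)$. \qed

\end{document}
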